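\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, hyperref, times}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\G{\Gamma}

\begin{document}

\title{Open books and Lefschetz fibrations of bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhupal and Ozbagci described planar Lefschetz fibrations, together with their wiring diagrams, on the Stein fillings of lens spaces with their canonical contact structures. Planar fibres are not available for a general Stein filling. Here we show that nevertheless the genus of the fibre never needs to be large: every compact Stein surface admits, up to deformation, a positive allowable Lefschetz fibration of genus at most five. The same algorithm shows that every closed contact $3$-manifold is supported by an open book of genus at most three. In particular, the support genus of Etnyre and Ozbagci is bounded over all contact $3$-manifolds.

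As an application, we obtain the same bound for the support genus of every Legendrian knot.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{bo2}, Bhupal and Ozbagci used a sequence of stabilizations to build a planar Lefschetz fibration on each Stein filling of $(L(p,q),\xi_{can})$, and in \cite{bo3} they converted these fibrations into unbraided wiring diagrams by the method of Plamenevskaya and Starkston \cite{ps}. In such a description the genus of the fibre is zero, whatever the filling, and all the complexity is carried by the holes. By a theorem of Wendl \cite{w}, the Stein fillings of any planar contact $3$-manifold have planar Lefschetz fibrations, and Baykur \cite{ba} has recently shown that there may be infinitely many such fillings. Planarity is, however, a strong restriction \cite{e1, oss}. For instance, by the work of Ghiggini, Golla and Plamenevskaya \cite{ggp}, the contact link of a normal surface singularity can be planar only if the singularity is rational with reduced fundamental cycle.

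If arbitrary genus is allowed, then every closed contact $3$-manifold is supported by an open book \cite{g}, and every compact Stein surface admits a positive allowable Lefschetz fibration over $D^2$ \cite{lp, ao, gp}. The genus produced by these constructions grows with the complexity of the input, and one would like to know how much of it is needed. To measure this, Etnyre and Ozbagci \cite{eo} defined the \emph{support genus} of a contact $3$-manifold to be the least genus of a page of a supporting open book. It is zero for overtwisted contact structures \cite{e1}, and the obstructions to planarity give examples where it is equal to one. It has been a basic problem since \cite{eo} to decide how large the support genus can be. Our first result says that it is bounded. Throughout the paper, manifolds are connected and oriented, and contact structures are positive and cooriented.

\begin{Thm}\label{thm: main} Every closed contact $3$-manifold is supported by an open book whose page has genus at most three. \end{Thm}

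The monodromy of the open book in Theorem~\ref{thm: main} comes as a product of Dehn twists of both signs. With two more handles in the page we can also preserve positivity, and with it any given Stein filling.

\begin{Thm}\label{thm: stein} Every compact Stein surface is deformation equivalent to the total space of a positive allowable Lefschetz fibration over $D^2$ whose fibre has genus at most five. \end{Thm}

In particular, these bounds hold for the contact link of any normal surface singularity and for all of its Milnor fibres, respectively. The genus of the Milnor open books, which are the ones coming from holomorphic functions, has no such bound (see \cite{bo1}). We do not claim that our constants are optimal, and we do not decide whether a contact $3$-manifold of support genus two or three exists.

The support genus of a Legendrian knot was introduced by Onaran \cite{o}. The proof of Theorem~\ref{thm: main} bounds this invariant as well.

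\begin{Cor}\label{cor: knot} Every Legendrian knot in a closed contact $3$-manifold lies on a page of a supporting open book of genus at most three, so that its contact framing agrees with the page framing. \end{Cor}

In \cite{ps} and \cite{bo3}, a Stein filling is recovered by removing disjoint disks from a blowup of $\mathbb{C}^2$. Theorem~\ref{thm: stein} gives a description of this kind for all Stein surfaces.

\begin{Cor}\label{cor: sections} Every compact Stein surface is diffeomorphic to the complement of a tubular neighbourhood of finitely many disjoint sections in a Lefschetz fibration over $D^2$, not necessarily relatively minimal, whose fibre is the closed surface of genus five. \end{Cor}

Both theorems are proved by an explicit sequence of Hurwitz moves, positive stabilizations and destabilizations. We think of a factorization of the monodromy as taking place in time. The feet of two $1$-handles of the page may pass each other, provided that the times at which the two handles are used are not interleaved. This can lower the genus, but for a general factorization it never applies. We therefore first stabilize many times, sweeping back and forth across the page and replacing each handle by a new copy whenever we pass it. Since consecutive sweeps run in opposite directions, the lifetimes of any two distant handles created in the same sweep are nested. The copies can then be sorted into a bounded number of parallel families.

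The move which passes one foot across another is an analogue of the exchange moves for arc presentations \cite{c} and closed braids. Our proof of it is in the spirit of the observation of Birman and Wrinkle \cite{bw} that an exchange move is a stabilization followed by a destabilization. The closest precedent we know for letting different parts of a monodromy share the same genus is a result of Orbegozo Rodriguez and Stenhede \cite{os}, by which the support genus does not increase under contact connected sum. The sweeps are modelled on the simulation of a tape by two stacks, or equivalently on two-page book embeddings of graphs \cite{bk}. None of these results is used in our proofs.

\section{Open books, Lefschetz fibrations, and ribbon graphs}\label{sec: prelim}

\subsection{From words to open books and Lefschetz fibrations}\label{subsec: words}

Let $F$ be a compact connected oriented surface with nonempty boundary, and let $D(a)$ denote the right-handed Dehn twist along a simple closed curve $a\subset F$.

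\begin{Def} {\em (Words)} A word on $F$ is a finite sequence $a_1,\ldots,a_r$ of homologically nontrivial simple closed curves in $F$, called letters, with exponents $\epsilon_1,\ldots,\epsilon_r\in\{\pm1\}$. Its monodromy is $D(a_1)^{\epsilon_1}\circ\cdots\circ D(a_r)^{\epsilon_r}$. A letter is positive if its exponent is $+1$, and a word is positive if all its letters are positive. \end{Def}

A word determines an open book, and hence a closed contact $3$-manifold. A positive word also determines a positive allowable Lefschetz fibration with fibre $F$, and hence a compact Stein surface up to deformation (see, for example, \cite{lvw}). Every closed contact $3$-manifold arises in this way \cite{g}, and so does every compact Stein surface up to deformation \cite{lp, ao, gp}.

We write words by concatenation, and let diffeomorphisms act on them letter by letter.

\begin{Def}\label{def: equiv} {\em (Equivalence of words)} Two words, possibly on different surfaces, are equivalent if they are related by the following moves and their inverses.
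\begin{enumerate}[\rm(M1)]
\item Isotope a letter, or apply an orientation-preserving diffeomorphism to the whole word.
\item Replace a subword $B\,c$, where $c$ is a positive letter, by $c\,D(c)^{-1}(B)$.
\item Attach an oriented $1$-handle to the surface, and insert anywhere in the word a positive letter which runs over this handle exactly once.
\end{enumerate}
We denote equivalence by $\sim$. \end{Def}

The move (M2) is a sequence of Hurwitz moves. The move (M3) is a positive stabilization: if we bring the new letter to the front of the word by Hurwitz moves, it changes by a diffeomorphism of the old surface, so it still runs over the new handle once. Therefore \emph{equivalent words determine contactomorphic contact $3$-manifolds} \cite{g, e2}. Moreover, the moves preserve positivity, and for a positive word (M3) adds a cancelling pair of Weinstein handles to the total space. Hence \emph{equivalent positive words determine deformation equivalent Stein surfaces} (see \cite{gp, ce}).

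\subsection{Replacing and exchanging handles}

A \emph{ribbon graph} $\G$ is a finite graph with a cyclic order of the half-edges at each vertex. We denote by $F(\G)$ the oriented surface which has a disk for each vertex and a band for each edge. A subgraph determines a subsurface, and we say that a curve is \emph{carried} by the subgraph if it lies in this subsurface.

Consider two vertices joined by two edges $e$ and $e'$, with one further half-edge $t$ at each vertex, and suppose that the cyclic order at both vertices is $(t,e,e')$. The edges $e$ and $e'$ form an annulus with core $c=e\cup e'$, and the two half-edges $t$ are attached to different boundary components of this annulus. Thus the paths joining them through $e$ and through $e'$ are spanning arcs of the annulus, which differ by one Dehn twist along $c$. The sign of the twist depends only on whether cyclic orders are read clockwise or counterclockwise. \emph{We fix this convention so that $D(c)^{-1}$ takes the path through $e$ to the path through $e'$.}

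\begin{Lem}\label{lem: replace} Let $AB$ be a word on $F(\G)$, and suppose that $B$ is carried by a subgraph $\G_0$. Let $e$ be an edge of $\G_0$ with distinct endpoints. Add to $\G$ an edge $e'$ with the same endpoints, so that in the subgraph $\G_0\cup e'$ the edge $e'$ immediately follows $e$ at both ends. Then
$$AB\sim A\,c\,B',$$
where $c$ is the positive letter $e\cup e'$, and $B'$ is obtained from $B$ by running over $e'$ instead of $e$. \end{Lem}

\begin{proof} By (M3) and (M2) we have $AB\sim AB\,c\sim A\,c\,D(c)^{-1}(B)$. In $F(\G_0\cup e')$, the curve $c$ can be isotoped to meet each strand of $B$ which runs over $e$ once, and to miss the rest of $B$. So $D(c)^{-1}(B)=B'$ by our convention. \end{proof}

Now suppose that $F$ is obtained by attaching bands to a possibly disconnected surface $F_0$. Each band has two \emph{feet} on $\partial F_0$. We say that a letter \emph{uses} a band if it runs over it.

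\begin{Def}\label{def: sep} {\em (Separated bands)} Two distinct bands are separated in a given word if the word can be written as $ABC$, with possibly empty subwords, so that one of the bands is used only by letters of $B$ and the other is used only by letters of $A$ and $C$. \end{Def}

Suppose that $e$ and $f$ are separated, and that a foot of $e$ is adjacent to a foot of $f$ along $\partial F_0$. Let $F'$ be the surface obtained by interchanging these two feet. Each letter lies in $F\setminus e=F'\setminus e$ or in $F\setminus f=F'\setminus f$, so the word defines a word on $F'$. We call this operation an \emph{exchange}. It does not change which letters use which bands, and so it preserves the set of separated pairs.

\begin{Lem}\label{lem: exchange} Words which differ by an exchange are equivalent. \end{Lem}

\begin{proof} Write the word as $ABC$, where $B$ does not use $f$, and $A$ and $C$ do not use $e$. By subdividing $F_0$ we may assume that $F$ comes from a ribbon graph and that the two feet are adjacent half-edges at a vertex $u$. Since the roles of $F$ and $F'$ are symmetric, we may also assume that the half-edge of $f$ follows that of $e$.

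Subdivide $e$ by a new vertex $m$, and let $s$ be the part of $e$ between the foot in question and $m$. Add an edge $s'$ from $u$ to $m$ which immediately follows the foot of $f$ at $u$ and immediately follows $s$ at $m$. Let $c=s\cup s'$. In the subgraph obtained by deleting $f$, which carries $B$ and $c$, the edge $s'$ immediately follows $s$ at both ends. As in Lemma~\ref{lem: replace}, we get
$$ABC\sim AB\,c\,C\sim A\,c\,B'\,C,$$
where $B'$ runs over $s'$ instead of $s$. In the last word, $c$ is the only letter which uses $s$, and it runs over $s$ once. We remove $c$ and $s$ by the inverse of (M3). What remains is the exchanged word on $F'$. \end{proof}

\section{Sweeping across the fibre}\label{sec: sweep}

\subsection{The model fibres}\label{subsec: model}

Fix an even integer $n\geq 4$. We describe a ribbon graph $\G$ with vertices $u_j,v_j$, for $0\leq j\leq n+1$. The vertices have four \emph{colours}: for odd $j$ the vertices $u_j$ and $v_j$ have colours $1$ and $3$, and for even $j$ they have colours $2$ and $4$, respectively.

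\begin{Def}\label{def: blocks} {\em (Blocks)} For $0\leq j\leq n$, the block $S_j$ consists of the vertices $u_j,v_j,u_{j+1},v_{j+1}$ together with three edges $x_j,y_j,z_j$, which join its vertex of colour $1$ to its vertices of colours $2,3,4$, respectively. We call $S_j$ odd or even according to the parity of $j$. The edges of an odd block are listed in the order $(x_j,y_j,z_j)$, and those of an even block in the order $(z_j,y_j,x_j)$. \end{Def}

The graph $\G$ is the union of the blocks. At each vertex $p$ we form a linearly ordered list $\lambda_p$, consisting of the edges at $p$ of the even block followed by those of the odd block. Explicitly,
\begin{align*}
\lambda_{u_j}&=(z_{j-1},y_{j-1},x_{j-1},x_j,y_j,z_j), & \lambda_{v_j}&=(y_{j-1},y_j) &&\text{for odd } j,\\
\lambda_{u_j}&=(x_j,x_{j-1}), & \lambda_{v_j}&=(z_j,z_{j-1}) &&\text{for even } j,
\end{align*}
where edges with index $-1$ or $n+1$ are omitted. The cyclic order at $p$ is the one induced by $\lambda_p$.

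For $1\leq j\leq n$, let $\a_j$ be the unique cycle in $S_{j-1}\cup S_j$. Thus $\a_j=y_{j-1}\cup y_j$ for odd $j$, and $\a_j=x_{j-1}\cup x_j\cup z_j\cup z_{j-1}$ for even $j$. These curves can meet only at the vertices $u_j$ with $j$ odd. The list $\lambda_{u_j}$ shows that there $\a_j$ crosses each of $\a_{j-1}$ and $\a_{j+1}$ once, while $\a_{j-1}$ and $\a_{j+1}$ are disjoint. So $\a_1,\ldots,\a_n$ is a chain, and the genus of $F(\G)$ is at least $n/2$. Since $\chi(\G)=2(n+2)-3(n+1)=1-n$, the surface $F(\G)$ has genus $n/2$ and connected boundary.

For Theorem~\ref{thm: stein} we need a variant $\G^+$, in which $S_0$ has two more edges $y_0'$ and $y_0''$ from $u_1$ to $v_1$. In all the lists we replace $y_0$ by $y_0'',y_0',y_0$, in this order. The cycles $\a_{-1}=y_0''\cup y_0'$ and $\a_0=y_0'\cup y_0$ extend our chain to a chain $\a_{-1},\a_0,\a_1,\ldots,\a_n$. As above, $F(\G^+)$ has genus $n/2+1$ and connected boundary.

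In either model, let $\b$ be one boundary component of a regular neighbourhood of the first three curves of the chain. We refer to $\b$ and the curves of the chain as the \emph{Humphries curves}. By Humphries' theorem \cite{h} (see also \cite[Section 4.4]{fm}), the Dehn twists along them generate the mapping class group relative to the boundary. Note that $\b$ is carried by $S_0\cup S_1\cup S_2\cup S_3$ in $\G$, and by $S_0\cup S_1$ in $\G^+$.

\subsection{The sweeping algorithm}\label{subsec: sweeping}

The following description applies to both models. For each edge $e$ of the model we will create copies $e^0=e,e^1,\ldots,e^N$ with the same endpoints. We write $S_j^k$ and $\lambda_p^k$ for the copies of $S_j$ and $\lambda_p$ formed by the edges with superscript $k$. The cyclic order at a vertex $p$ is always the one induced, on the edges created so far, by the concatenated list
\begin{equation}\label{eq: order}
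\lambda_p^0\,\lambda_p^2\,\lambda_p^4\cdots\;\lambda_p^1\,\lambda_p^3\,\lambda_p^5\cdots .
\end{equation}

At each stage the most recent copies of the edges form the \emph{current subgraph}. The word is divided by a bar as $A\,|\,B$, where $B$ is carried by the current subgraph. At the start, $A$ is empty and $B$ is a given word on the model. To \emph{move} an edge whose current copy is $e^{k-1}$ means to add $e^k$ and to apply Lemma~\ref{lem: replace}, which replaces $A\,|\,B$ by $A\,c\,|\,B'$ with $c=e^{k-1}\cup e^k$.

\begin{Def}\label{def: sweep} {\em (Sweeps and steps)} The $k$th sweep moves every edge once, creating the copies with superscript $k$. It is divided into steps, which move the following sets of blocks, in the order shown:
\begin{align*}
&\{S_0,S_1\},\ \{S_2,S_3\},\ \ldots,\ \{S_{n-2},S_{n-1}\},\ \{S_n\} &&\text{for odd } k,\\
&\{S_{n-1},S_n\},\ \{S_{n-3},S_{n-2}\},\ \ldots,\ \{S_1,S_2\},\ \{S_0\} &&\text{for even } k.
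\end{align*}
Within a step the odd block is moved first. The edges of a block are moved in the reverse of their listed order. \end{Def}

\begin{Lem}\label{lem: legal} The hypothesis of Lemma~\ref{lem: replace} holds each time an edge is moved. At every stage, forgetting the superscripts identifies the current subgraph with the model as a ribbon graph. \end{Lem}

\begin{proof} In sweeps of both kinds, each odd block is moved before both of its neighbours. Hence, if $\lambda_p=(r_1,\ldots,r_d)$, the edges at $p$ are moved in the order $r_d,r_{d-1},\ldots,r_1$. When we are about to move $r_i$ in the $k$th sweep, the current edges at $p$ are
$$r_1^{k-1},\ldots,r_i^{k-1},r_{i+1}^k,\ldots,r_d^k.$$
By \eqref{eq: order} they occur in this cyclic order, and among them the new edge $r_i^k$ is inserted immediately after $r_i^{k-1}$. Both claims follow. \end{proof}

By Lemma~\ref{lem: legal} we may always regard $B$ as a word on the model, and as such it is not changed by moving an edge. We allow two further operations during the algorithm.

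\smallskip
\noindent{\bf Releasing a letter:} Suppose that we are between two consecutive steps of one sweep, and that the first letter of $B$ is carried by the current copies of the blocks of these two steps. Then we may move the bar past this letter. The word itself does not change.

\smallskip
\noindent{\bf Twisting a step:} Let $P$ be the union of the blocks of a step of the $k$th sweep, and suppose that this step replaces $A\,|\,B$ by $AC\,|\,B'$. Let $\g$ be a simple closed curve carried by $P^{k-1}$, and let $g=D(\g)^{\pm1}$. We may instead apply $g^{-1}$ to the whole word, perform the step, and then apply $g$, extended by the identity over the new bands. The curve $\g$ shares no edge with the new current subgraph. Moreover, at each vertex the edges of $P^{k-1}$ are consecutive in \eqref{eq: order}, so $\g$ can be isotoped off the new current subsurface. Thus $g$ fixes every curve in that subsurface, and we obtain
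\begin{equation}\label{eq: twist}
A\,|\,B\ \sim\ A\,g(C)\,|\,(g^{-1}(B))'.
\end{equation}
The letters of $g(C)$, like those of $C$, are positive and are carried by $P^{k-1}\cup P^k$. As a word on the model, $B$ has been replaced by $g^{-1}(B)$.

\smallskip
We say that a word is \emph{swept} if it results from $N\geq2$ complete sweeps, with any releases and twisted steps, and $B$ is empty at the end.

\begin{Prop}\label{prop: sweep} The following words are equivalent to swept words:
\begin{enumerate}[\rm(a)]
\item any word on $F(\G)$ whose letters are Humphries curves, and
\item any word on $F(\G^+)$.
\end{enumerate}\end{Prop}

\begin{proof} (a) Each Humphries curve is carried by the blocks of two consecutive steps of an odd sweep. For $\b$ these are the first two steps. Hence we can release a letter in every odd sweep until $B$ is empty.

(b) Let $b$ be the first letter of $B$, viewed on the model. It is nonseparating, since it is homologically nontrivial and $\partial F(\G^+)$ is connected. So some product of Dehn twists along Humphries curves and their inverses takes $b$ to $\a_1$. In $\G^+$, every Humphries curve is carried by a pair of adjacent blocks, and every such pair is a step of either the odd or the even sweeps. By \eqref{eq: twist}, we can therefore apply the factors of this product to $B$ one at a time, in finitely many sweeps. The first letter of $B$ is then $\a_1$, and we release it after the first step of the next odd sweep. This lowers the number of letters of $B$ by one, and we repeat. \end{proof}

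\subsection{An example}\label{ex: example} Let $n=4$. The first two sweeps consist of six steps, in which the blocks are moved in the order
$$\underbrace{S_1,S_0}_{1},\quad \underbrace{S_3,S_2}_{2},\quad \underbrace{S_4}_{3},\qquad \underbrace{S_3,S_4}_{4},\quad \underbrace{S_1,S_2}_{5},\quad \underbrace{S_0}_{6}.$$
The copies with superscript $1$ are created and abandoned in the following steps.
$$\begin{array}{c|ccccc}
 & S_0^1 & S_1^1 & S_2^1 & S_3^1 & S_4^1\\ \hline
\text{created} & 1&1&2&2&3\\
\text{abandoned} & 6&5&5&4&4
\end{array}$$
A letter $\b$ of $\G$ may be released between steps $1$ and $2$, where it is carried by $S_0^1\cup S_1^1\cup S_2^0\cup S_3^0$. Even so, $S_0^1$ is not used from the beginning of step $2$ to the end of step $5$, and this period contains every use of $S_2^1$. Hence the edges of $S_0^1$ are separated from those of $S_2^1$. The same holds for any two copies in the table which are not adjacent.

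\subsection{Separated edges in a swept word}

A swept word is a concatenation of subwords, one for each step, with released letters between some of them. We will also call these subwords steps. By construction, the following holds for all $j$ and $k$.

\begin{enumerate}
\item[($*$)] A letter which uses an edge of $S_j^k$ either belongs to the step of the $k$th sweep which moves $S_j$, or is released between that step and the next one, or belongs to the step of the $(k+1)$st sweep which moves $S_j$, or is released between that step and the previous one.
\end{enumerate}

\begin{Lem}\label{lem: nested} Consider a word satisfying $(*)$, and two distinct copies $S_i^k$ and $S_j^l$ with $k\equiv l \pmod 2$. Unless $k=l$ and $|i-j|=1$, every edge of $S_i^k$ is separated from every edge of $S_j^l$. \end{Lem}

\begin{proof} Edges with superscript $k$ are used only during the $k$th and $(k+1)$st sweeps. This proves the lemma when $|k-l|\geq2$.

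Suppose that $k=l$ and $|i-j|\geq2$, and assume first that $0<k<N$. The blocks $S_i$ and $S_j$ never belong to the same step. We may assume that the $k$th sweep moves $S_i$ in an earlier step than $S_j$. The next sweep runs in the opposite direction, so it moves $S_j$ in an earlier step than $S_i$. Consider the subword which begins with the step moving $S_j$ in the $k$th sweep and ends with the step moving $S_j$ in the $(k+1)$st sweep. By $(*)$, it contains every letter which uses $S_j^k$ and no letter which uses $S_i^k$. If $k=0$ or $k=N$, only one of the two sweeps is present, and we let the subword extend to the beginning or to the end of the word, respectively. \end{proof}

\section{From swept words to fibres of small genus}\label{sec: sort}

The sweeping algorithm increases the genus of the fibre. We now remove almost all of it.

\begin{Prop}\label{prop: sort} A swept word obtained from the model $\G$ is equivalent to a word on a surface of genus at most three. A swept word obtained from the model $\G^+$ is equivalent to a word on a surface of genus at most five. \end{Prop}

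\subsection{The sorting algorithm}

We prove Proposition~\ref{prop: sort} in four stages.

\smallskip
\noindent{\bf Stage I (Joining the vertices of each colour):} For each colour, we join the vertices of that colour into a cycle by new edges, in the order of their indices. At a vertex $p$ we place the incoming and the outgoing edge of this cycle so that the cyclic order becomes
\begin{equation}\label{eq: ring}
(\text{incoming},\ \lambda_p^0\,\lambda_p^2\cdots,\ \text{outgoing},\ \lambda_p^1\,\lambda_p^3\cdots).
\end{equation}

Each new edge is added by a move (M3), as follows. Two consecutive vertices of one colour have indices $j$ and $j+2$, where $0\leq j\leq n-1$, and they are joined by an embedded path in $S_j^1\cup S_{j+1}^1$. The new letter is the union of this path and the new edge. The pair $\{S_j,S_{j+1}\}$ is a step of either the first or the second sweep, and we insert the letter into that step. For the last edge of each cycle, which joins the last vertex to the first, the new letter is the cycle itself, and we insert it into any step. With these choices $(*)$ continues to hold.

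The four cycles thicken to disjoint annuli $R_1,R_2,R_3,R_4$, indexed by colour. From now on we regard the surface as obtained by attaching the bands $e^k$ to $F_0=R_1\cup R_2\cup R_3\cup R_4$. By \eqref{eq: ring}, the bands with even superscript are attached along one boundary circle of each annulus, and the bands with odd superscript along the other. We call these two collections of circles and bands the two \emph{sides}.

In the next two stages we treat each side separately. Fix a side, and denote its circles by $C_i\subset\partial R_i$. We read cyclic orders along $C_i$ in the same sense as around the vertex disks.

\smallskip
\noindent{\bf Stage II (Separating odd blocks from even blocks):} Each block has exactly one vertex of each colour. So for each copy $S_j^k$ on our side, its feet on $C_i$ are consecutive. We call this set of feet a \emph{bunch}. By Lemmas~\ref{lem: exchange} and~\ref{lem: nested}, we can pass one bunch across an adjacent bunch, unless the two belong to $S_j^k$ and $S_{j+1}^k$ for some $j$ and $k$.

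We claim that the bunches on $C_i$ can be put in any cyclic order. Represent the bunch of $S_j^k$ by a point $\theta_j^k\in C_i$, and consider the open set $\mathcal{U}$ of all configurations for which $\theta_j^k\neq\theta_{j+1}^k$ for all $j$ and $k$. For each $k$, such a configuration is determined by the point $\theta_0^k$ and the $n$ oriented angles from $\theta_j^k$ to $\theta_{j+1}^k$. Thus $\mathcal{U}$ is a product of copies of $S^1\times(0,2\pi)^n$, and it is connected. Along a generic path in $\mathcal{U}$ the cyclic order changes by finitely many transpositions of adjacent points, and each of them is allowed. This proves the claim.

We use it to arrange that on each $C_i$ the bunches of the even blocks fill one interval and the bunches of the odd blocks fill the complementary interval.

\smallskip
\noindent{\bf Stage III (Forming parallel families):} We say that $x_j^k,y_j^k,z_j^k$ have \emph{types} $x,y,z$ if $j$ is even, and types $\bar x,\bar y,\bar z$ if $j$ is odd. In the model $\G^+$ the copies of $y_0'$ and $y_0''$ form two more types, $y'$ and $y''$.

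By Lemma~\ref{lem: nested}, inside each of the intervals obtained in Stage II we may exchange any two adjacent feet from different bunches. So we can realize any order of the feet in that interval which keeps the order inside each bunch. A bunch has at most one foot of each type, and the types occur in the same order in all the bunches of the interval. Therefore we can make the feet of each type consecutive, and order the feet of one type as we please. For the model $\G$ the types then occur in the cyclic orders
\begin{equation}\label{eq: types}
C_1\colon (z,y,x,\bar x,\bar y,\bar z),\qquad C_2\colon (x,\bar x),\qquad C_3\colon (y,\bar y),\qquad C_4\colon (z,\bar z).
\end{equation}
For $\G^+$, the symbol $y$ is replaced by $y'',y',y$ on both $C_1$ and $C_3$.

All the bands of a given type join $C_1$ to one and the same other circle. We put their feet in opposite orders on these two circles, so that they are parallel. They are then disjoint strips of a single wide band, and the wide bands are attached according to \eqref{eq: types}.

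\smallskip
\noindent{\bf Stage IV (Counting the genus):} Let $F$ be the surface obtained after sorting both sides. It is a subsurface of the surface $\widehat F$ formed by $F_0$ and the wide bands. Cutting $\widehat F$ along the cores of the four annuli gives two pieces, one for each side. If we cap off the four cores in one piece by disks, we get the ribbon graph surface with four vertices and the cyclic orders \eqref{eq: types}.

In this ribbon graph, the edges $x$ and $\bar x$ form a loop whose ends are adjacent at the first vertex, and the same is true of $\bar z$ and $z$. Deleting such a loop does not change the genus. For the model $\G$, what remains is two vertices joined by $y$ and $\bar y$, which gives an annulus. So each piece is planar, and it embeds in a sphere with four holes whose boundary circles are the four cores. It follows that $\widehat F$ embeds in the double of a sphere with four holes, which is a closed surface of genus three.

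For the model $\G^+$, what remains is two vertices joined by four edges. This surface has Euler characteristic $-2$ and nonempty boundary, so its genus is at most one. Hence $\widehat F$ embeds in the double of a torus with four holes, which has genus five. Since the genus of $F$ is at most that of any surface containing it, Proposition~\ref{prop: sort} is proved. \qed

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm: main}] Choose a supporting open book for the given contact $3$-manifold. After positive stabilizations, its page has connected boundary and genus $h\geq2$. We identify the page with $F(\G)$ for $n=2h$. By Humphries' theorem, the monodromy is that of a word whose letters are Humphries curves. By Proposition~\ref{prop: sweep}(a) and Proposition~\ref{prop: sort}, this word is equivalent to a word on a surface of genus at most three. The latter determines the same contact $3$-manifold, by Section~\ref{subsec: words}. \end{proof}

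\begin{proof}[Proof of Theorem~\ref{thm: stein}] The given Stein surface is determined, up to deformation, by a positive word. Using (M3), we arrange that the fibre has connected boundary and genus $h\geq3$, and we identify it with $F(\G^+)$ for $n=2h-2$. By Proposition~\ref{prop: sweep}(b) and Proposition~\ref{prop: sort}, the word is equivalent to a word on a surface of genus at most five. By Section~\ref{subsec: words}, this word is positive and determines a deformation equivalent Stein surface. \end{proof}

\begin{Rem} As in the planar case, the complexity is transferred to the boundary of the fibre. Suppose that the initial word in the proof of Theorem~\ref{thm: main} has $r\geq1$ letters. Then $N=2r$ sweeps suffice, and the final page consists of four annuli and $3(2h+1)(2r+1)$ bands. Hence the new open book has at most $3(2h+1)(2r+1)+2$ binding components. \end{Rem}

\subsection{Proofs of the corollaries}

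\begin{proof}[Proof of Corollary~\ref{cor: knot}] Any Legendrian knot is the Legendrian realization of a homologically nontrivial curve $a$ on a page of some supporting open book. The page, the monodromy and the curve $a$ determine the contact manifold together with the knot up to contactomorphism, and a positive stabilization of the open book changes neither (see \cite{e2, o}).

We record $a$ as an additional letter with exponent zero. A word $A\,a\,B$ then stands for the curve $a$ on the page of the open book given by the word $BA$. A move (M2) either leaves the monodromy of $BA$ and the curve $a$ unchanged or, when $c$ passes $a$, transforms both by the same diffeomorphism. A move (M3) is a positive stabilization of this open book. So equivalent words determine the same Legendrian knot.

Stabilize so that the page has connected boundary and genus at least two. Then $a$ is nonseparating, and we identify the page with $F(\G)$ in such a way that $a=\a_1$. The proof of Theorem~\ref{thm: main} makes no use of the exponents of the initial letters, so it applies to the word with the additional letter. \end{proof}

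\begin{proof}[Proof of Corollary~\ref{cor: sections}] Take the Lefschetz fibration given by Theorem~\ref{thm: stein}, and stabilize it, if necessary, so that the fibre has genus five. Cap off each boundary component of the fibre by a disk. On the total space this attaches one copy of $D^2\times D^2$ for each boundary component, and produces a Lefschetz fibration over $D^2$ with closed fibres. The centres of the capping disks form disjoint sections, and the attached pieces are tubular neighbourhoods of these sections. \end{proof}

\begin{thebibliography}{99}

\bibitem{ao} S. Akbulut and B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001), 319--334.

\bibitem{ba} R. \.{I}. Baykur, \emph{Planar contact 3-manifolds with infinitely many Stein fillings}, arXiv:2607.21303.

\bibitem{bk} F. Bernhart and P. C. Kainen, \emph{The book thickness of a graph}, J. Combin. Theory Ser. B 27 (1979), 320--331.

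\bibitem{bo1} M. Bhupal and B. Ozbagci, \emph{Milnor open books of links of some rational surface singularities}, Pacific J. Math. 254 (2011), 47--65.

\bibitem{bo2} M. Bhupal and B. Ozbagci, \emph{Symplectic fillings of lens spaces as Lefschetz fibrations}, J. Eur. Math. Soc. 18 (2016), 1515--1535.

\bibitem{bo3} M. Bhupal and B. Ozbagci, \emph{Unbraided wiring diagrams for Stein fillings of lens spaces}, arXiv:2202.09117.

\bibitem{bw} J. S. Birman and N. C. Wrinkle, \emph{On transversally simple knots}, J. Differential Geom. 55 (2000), 325--354.

\bibitem{ce} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem{c} P. R. Cromwell, \emph{Embedding knots and links in an open book I: Basic properties}, Topology Appl. 64 (1995), 37--58.

\bibitem{e1} J. B. Etnyre, \emph{Planar open book decompositions and contact structures}, Int. Math. Res. Not. 2004, no. 79, 4255--4267.

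\bibitem{e2} J. B. Etnyre, \emph{Lectures on open book decompositions and contact structures}, in: Floer homology, gauge theory, and low-dimensional topology, Clay Math. Proc. 5 (2006), 103--141.

\bibitem{eo} J. B. Etnyre and B. Ozbagci, \emph{Invariants of contact structures from open books}, Trans. Amer. Math. Soc. 360 (2008), 3133--3151.

\bibitem{fm} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Math. Ser. 49, 2012.

\bibitem{ggp} P. Ghiggini, M. Golla and O. Plamenevskaya, \emph{Surface singularities and planar contact structures}, Ann. Inst. Fourier 70 (2020), 1791--1823.

\bibitem{g} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol. II, 405--414.

\bibitem{gp} E. Giroux and J. Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017), 963--997.

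\bibitem{h} S. P. Humphries, \emph{Generators for the mapping class group}, in: Topology of low-dimensional manifolds, Lecture Notes in Math. 722 (1979), 44--47.

\bibitem{lvw} S. Lisi, J. Van Horn-Morris and C. Wendl, \emph{On symplectic fillings of spinal open book decompositions I: Geometric constructions}, arXiv:1810.12017.

\bibitem{lp} A. Loi and R. Piergallini, \emph{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent. Math. 143 (2001), 325--348.

\bibitem{o} S. Onaran, \emph{Invariants of Legendrian knots from open book decompositions}, Int. Math. Res. Not. 2010, no. 10, 1831--1859.

\bibitem{os} M. Orbegozo Rodriguez and E. Stenhede, preprint on the support genus of contact connected sums.

\bibitem{oss} P. Ozsv\'ath, A. I. Stipsicz and Z. Szab\'o, \emph{Planar open books and Floer homology}, Int. Math. Res. Not. 2005, no. 54, 3385--3401.

\bibitem{ps} O. Plamenevskaya and L. Starkston, \emph{Unexpected Stein fillings, rational surface singularities and plane curve arrangements}, Geom. Topol. 27 (2023), 1083--1202.

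\bibitem{w} C. Wendl, \emph{Strongly fillable contact manifolds and $J$-holomorphic foliations}, Duke Math. J. 151 (2010), 337--384.

\end{thebibliography}

\end{document}
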